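# Strict monotonicity of the velocity and a sharp ballisticity threshold for random walks in two-valued random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give each site of $\mathbb Z^d$, $d\ge2$, one of two nearest-neighbour step distributions with different means, independently with probabilities $p$ and $1-p$. We prove that, unless the walk is confined to a line, its velocity is strictly monotone in $p$. The walk is therefore ballistic for all but at most one value of $p$. We also prove continuity of the velocity on $(0,1)$, and an invariance principle whenever the velocity is nonzero. No ellipticity or smallness is assumed. In particular, the random walk in the orthant model is ballistic for every $p\ne1/2$ in every dimension $d\ge2$. This settles conjectures of Holmes and Salisbury.

## 1. Introduction

Let $d\ge2$, and let $\mu_0,\mu_1$ be probability measures on $\{\pm e_1,\dots,\pm e_d\}$ with means $v_0,v_1$. Our standing assumption is

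**(H)** $\mu_0$ and $\mu_1$ are not both supported on the same coordinate axis.

Let $(\omega(x))_{x\in\mathbb Z^d}$ be i.i.d. Bernoulli$(p)$ variables. The walk $(X_n)$ starts at $0$, and from $x$ it takes a step with law $\mu_{\omega(x)}$. Write $P^\omega$ for its quenched law and $P_p$ for the joint law of walk and environment. Put $N_n=\sum_{t<n}\omega(X_t)$.

Holmes and Salisbury [4] proved that the velocity is deterministic. Precisely, if $v_0\ne v_1$, there is a constant $\phi(p)\in[0,1]$ such that, almost surely,
$$N_n/n\to\phi(p),\qquad X_n/n\to v(p)=v_0+\phi(p)(v_1-v_0).\tag{1.1}$$

Call a sequence *negligible* if it is $O(n^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

**Theorem 1.1.** *Assume (H) and $v_0\ne v_1$.*

*(a) The function $\phi$ is strictly increasing on $[0,1]$ and continuous on $(0,1)$. In particular, $v(p)=0$ for at most one $p$.*

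*(b) For $p\in(0,1)$ and $\epsilon>0$, the probability $P_p(|X_n/n-v(p)|>\epsilon)$ is negligible.*

*(c) If $p\in(0,1)$ and $v(p)\ne0$, then $(X_{\lfloor nt\rfloor}-ntv(p))/\sqrt n$ converges under $P_p$ to a Brownian motion, possibly degenerate. Unless both $\mu_i$ are point masses, the same holds under $P^\omega$ for almost every $\omega$.*

Assumption (H) cannot be dropped, since on $\mathbb Z$ the velocity can vanish on a whole interval of densities [14].

If $\mu_0(e)=\mu_1(-e)$, symmetry gives $\phi(1/2)=1/2$. So if also $v_1\ne0$, the walk is ballistic exactly when $p\ne1/2$. The main example is the *orthant model*, in which $\mu_1$ is uniform on $\{e_1,\dots,e_d\}$ and $\mu_0$ is uniform on $\{-e_1,\dots,-e_d\}$.

**Corollary 1.2.** *In the orthant model in any dimension $d\ge2$, the speed $v(p)\cdot(1,\dots,1)$ is strictly increasing on $[0,1]$. It is positive for every $p>1/2$.*

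The core of the paper is the following dichotomy, whose proof does not use (1.1).

**Theorem 1.3.** *Assume (H). Let $0<p_-<p_+<1$ and $f\in[0,1]$. For some $c>0$, at least one of the sequences*
$$P_{p_+}\big(N_n\le(f+c)n\big),\qquad P_{p_-}\big(N_n\ge(f-c)n\big)$$
*is negligible.*

### Previous results

Walks of this kind were the original motivation for the arrow systems of Holmes and Salisbury [1]. Those systems compare the walk with a one-dimensional excited walk, and give transience and positive speed when $p$ is large. Weak monotonicity of the velocity was proved in [2].

For the planar orthant model, ballisticity was proved in [3] above an oriented percolation threshold. This threshold is about $0.5956$ and is known to exceed $0.573$. That paper left the remaining densities open and conjectured strict monotonicity on $[0,1]$. Beekenkamp [5] proved ballisticity above a corresponding percolation threshold in every dimension. Ballisticity for all $p\ne1/2$ is still described only as believed in [4], from October 2026.

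Theorem 1.1 also covers uniformly elliptic examples such as $\mu_1(e)=\mu_0(-e)=\frac1{2d}+\epsilon\,e\cdot e_1$. There the criteria of Kalikow [10] and Sznitman [16] require $|p-1/2|$ to exceed a threshold depending on $\epsilon$. Expansion methods treat some high-dimensional models [9]. Reference [4] reports an announcement by OpenAI that directional transience implies ballisticity under uniform ellipticity. That statement takes transience as a hypothesis, and we do not use it.

The closest analogue of our theorem is the sharp threshold of Conchon-Kerjan, Kious and Rodriguez [8], for a one-dimensional walk in a *dynamic* environment. We do not address recurrence at the density where the velocity vanishes.

### Outline

Consider the quenched gain $F_n(\omega)=E^\omega N_n-fn$. In a direction orthogonal to $v_1-v_0$, the walk is a martingale plus a constant drift. It therefore spends at most about $\sqrt k$ out of $k$ time blocks in any one slab. Sections 3 and 4 use this to show that a likely gain at one suitable scale persists at all larger scales.

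Section 5 finds scales at which the deviations from $fn$ that we need to control are large and are not carried by rare events. Section 6 shows that a small change of $p$, in one direction or the other, turns these deviations into a likely gain.

The two-stack representation comes from [2, 4], and the transversal martingale appears in [3]. The renormalization is in the spirit of [7, 8]. Section 6 combines hypercontractivity, as in [11], with the averaging over translates of [6].

## 2. The arrow system

Constants $c,C>0$ may depend on $\mu_0,\mu_1$ and on the fixed densities. We write $\tau_x\omega=\omega(x+\cdot)$.

### Two stacks

Let $(\xi^1_i)_{i\ge1}$ and $(\xi^0_j)_{j\ge1}$ be i.i.d. sequences with laws $\mu_1$ and $\mu_0$, independent of each other and of $\omega$. We call them the *stacks*. For $u=(i,j)\in\mathbb Z_{\ge0}^2$ put $|u|=i+j$ and
$$S(u)=\xi_1^1+\dots+\xi_i^1+\xi_1^0+\dots+\xi_j^0 .$$
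Place an east arrow at $u$ if $\omega(S(u))=1$, and a north arrow otherwise. Let $N_n^u$ be the number of east steps among the first $n$ steps of the arrow path from $u$. The image under $S$ of the path from $0$ has law $P^\omega$, and $N_n^0=N_n$.

Paths starting on the same antidiagonal cannot cross without meeting, so they keep their weak order. For the same reason, $N_n^u$ is increasing in $\omega$. If $u=(i,j)\le u'=(i',j')$ coordinatewise and $h=|u'|-|u|$, then
$$N_h^u\ge i'-i\quad\Longrightarrow\quad N_n^u\ge N_n^{u'}-h.\tag{2.1}$$
Indeed, order gives $N^u_{h+n}\ge N_n^{u'}$, and $N^u_{h+n}\le N_n^u+h$.

Let $\mathcal F_{(i,j)}=\sigma(\xi^1_1,\dots,\xi^1_i,\xi^0_1,\dots,\xi^0_j)$, with environments regarded as fixed. A random point $U$ is a *stopping point* if $\{U=u\}\in\mathcal F_u$ for every $u$. Summing over $u$ shows that the stack entries beyond a stopping point are *fresh*: they have their original law and are independent of the point and of the earlier entries.

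A *strategy* is a north-east path from $0$ whose direction at $u$ is $\mathcal F_u$-measurable. The arrow path is one example. The position of a strategy at a stopping time is a stopping point.

Exchanging the two types replaces $(p,f,N_n)$ by $(1-p,1-f,n-N_n)$. We call this *mirror symmetry*.

### Transversal motion

By (H), the span of the two supports contains a unit vector $\lambda$ orthogonal to $v_1-v_0$. Put $\bar v=\lambda\cdot v_0=\lambda\cdot v_1$ and $Y(u)=\lambda\cdot S(u)$. Along any strategy, $Y-\bar vt$ is a martingale with increments bounded by $2$.

Call type $i$ *active* if $\lambda\cdot\xi^i_1$ is not almost surely zero. At least one type is active. A step is active if its type is.

**Lemma 2.1.** *Let $1\le n\le T$ and $L\ge1$. Put $D=L\sqrt n$ if $\bar v=0$, and $D=n$ otherwise. For any strategy, the following hold outside an event of probability $C(T/n)e^{-cL^2}$.*

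*(a) $|Y(u+w)-Y(u)|\le D$ whenever $|u|\le T$ and $|w|\le n$.*

*(b) For every interval $I$ of length $D$, the strategy takes at most $CL^2\sqrt{nT}$ active steps from $\{Y\in I\}$ before time $T$.*

*Proof.* Part (a) is trivial if $\bar v\ne0$. Otherwise, cut the first $2T$ entries of each stack into pieces of length $n$ and apply the maximal Azuma inequality to each piece.

For (b), the same inequality lets us assume $|Y-\bar vt|\le L\sqrt T$ up to time $T$. If $\bar v\neq0$, the time spent in $I$ is then at most $1+(n+2L\sqrt T)/|\bar v|$.

If $\bar v=0$, it suffices to treat $O(\sqrt{T/n})$ fixed intervals $I$. Take a convex $\psi$ with $|\psi'|\le3D$ and with $\psi''=1$ on the $1$-neighbourhood of $I$. Every step increases $\psi(Y)$ in conditional mean, and an active step from $I$ increases it by at least $c$. Azuma's inequality for the martingale part of $\psi(Y)$ bounds the number of such steps by $CDL\sqrt T$, except with probability $e^{-cL^2}$. ∎

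Until Section 7, a time horizon $T$ always comes with $L=\log T$ and $\Lambda=\lceil\log T\rceil^8$. Then Lemma 2.1 holds w.o.p., and for large $T$ the bound in (b) is at most $\Lambda\sqrt{nT}$.

**Lemma 2.2.** *Let $q\in(0,1)$. Under $P_q$, w.o.p., any $\Lambda$ consecutive steps of any arrow path in $[0,2T]^2$ include both an east step and a north step.*

*Proof.* Along a row or a column, $S$ is a nearest-neighbour walk with i.i.d. steps. Such a walk visits $r$ sites in $Cr^2$ steps with probability at least $1/2$. So on $\Lambda$ consecutive points it visits $\Lambda^{1/4}$ sites, except with probability $e^{-c\sqrt\Lambda}$. These sites all have the same type with probability at most $2e^{-c\Lambda^{1/4}}$. Take a union bound. ∎

Inactive steps do not change $Y$. The two lemmas therefore give, w.o.p. for the arrow path and for every interval $I$ of length $D$,
$$\#\{t<T:\lambda\cdot X_t\in I\}\le2\Lambda^2\sqrt{nT}.\tag{2.2}$$

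### Quantile paths

Fix $p\in(0,1)$ and $f\in[0,1]$. Let $\widehat P$ be $P_p$ conditioned on the stacks. It is a product measure in $\omega$, so Harris's inequality applies: increasing events are positively correlated, and so are decreasing events. Put
$$\theta_n(y)=\widehat P(N_n\ge y),\qquad Q_n(\alpha)=\max\{y:\theta_n(y)\ge\alpha\},\qquad Q_n=Q_n(1/2).$$
Then $\widehat P(N_n\ge Q_n(\alpha))\ge\alpha$ and $\widehat P(N_n\le Q_n)\ge1/2$.

The *quantile path* $n\mapsto(Q_n(\alpha),n-Q_n(\alpha))$ is a strategy that does not depend on $\omega$. It is a north-east path because $N_n\le N_{n+1}\le N_n+1$. From $(i,j)$ it moves east exactly when $\theta_{i+j+1}(i+1)\ge\alpha$. This quantity is the $\widehat P$-probability that the arrow path leaves $[0,i]\times[0,j]$ by an east step, so it is $\mathcal F_{(i,j)}$-measurable.

Define $Q_n^u(\alpha)$ in the same way from $N_n^u$. Quantile paths of one level that start on the same antidiagonal keep their order.

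Our measure of deviation is
$$\sigma_n=E_p|N_n-Q_n|=\sum_yE\min\{\theta_n(y),1-\theta_n(y)\},$$
$$s_n=\sigma_n+|E_pN_n-fn|,\qquad \bar s_n=\max_{t\le n}s_t.$$
These quantities are invariant under mirror symmetry, and $s_n\le2n$.

Finally, let $\omega'$ be an independent environment of density $p$, and let $N'_t$ be defined from $\omega'$ and the same stacks. From now on $E^\omega$ also averages over $\omega'$. Put
$$F_t(\omega)=E^\omega N_t-ft,\qquad Z_t(\omega)=|E_pN_t-ft|+2E^\omega(N_t'-N_t)_+ .$$
We have $E_p|N_t-N_t'|\le2\sigma_t$. Together with monotonicity in $\omega$, this gives for $q\ge p$
$$0\le E^\omega|N_t-N_t'|\le F_t+Z_t,\qquad Z_t\le3t,\qquad E_qZ_t\le2s_t,\qquad E_p|F_t|\le2s_t.\tag{2.3}$$

## 3. A block inequality

**Lemma 3.1.** *Let $q\in[p,1)$. There is a negligible sequence $\varepsilon_T$ such that the following holds for all large $T$. Let $T=kn$ with integers $2\le k\le n$, let $m\ge1$ be an integer, and suppose*
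$$0<\zeta\le k^{-2},\qquad k\le H\le T^2,\qquad |G|\le H.$$
*Put $\pi=P_q(F_n<G)$ and $M=k\Lambda^3/\zeta$. Then*
$$\begin{aligned}E_q\big(kG-m\Lambda^3\sqrt k\,H-F_T\big)_+\le{}&2kH(M\pi)^m+M\,E_q(-H-F_n)_+\\&+\zeta k\max_{t\le T}E_q(Z_t-kH)_++\varepsilon_T.\end{aligned}$$

We call the second and third terms on the right the *tail terms*. By (2.3), their sum is at most $2Ms_n+2\zeta k\bar s_T$, and they vanish if $H\ge3n$.

*Proof.* **Step 1: rounding.** We round the position of the arrow path to a small set of points that does not depend on $\omega$, while keeping the stacks fresh.

Let $u=(i,j)$ with $|u|=t<T$. Let $t'$ be the last time at which the $\omega'$-path lies in $[0,i]\times[0,j]$, and put $\rho(u)=t-t'$. For fixed $\omega'$, this is $\mathcal F_u$-measurable, and $|i-N'_t|\le\rho(u)$.

Let $\mathcal R$ be the event that the conclusion of Lemma 2.2 holds for both $\omega$ and $\omega'$. On $\mathcal R$,
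$$\rho(u)\le\Lambda(|i-N'_t|+1).$$
For example, if the exit is by an east step, then $N'_{t'}=i$ and $N'_t-i\ge\lfloor\rho(u)/\Lambda\rfloor$.

Put $\eta=\zeta/(2\Lambda^2)$. Let $\ell$ be the largest power of $2$ not exceeding $\max\{1,\eta\rho(u)\}$, and define
$$u^*=\big(\ell\lceil i/\ell\rceil,\ \ell\lceil j/\ell\rceil+\Lambda\ell\big).$$
Then $h=|u^*|-|u|$ satisfies $\Lambda\ell\le h\le2\Lambda+\zeta\rho(u)/\Lambda\le n$. On $\mathcal R$ we have $N_h^u\ge\ell$, so (2.1) gives
$$N_n^u\ge N_n^{u^*}-3\Lambda-\zeta|i-N_t'|.\tag{3.1}$$

On one antidiagonal, the points with a given $\ell$ satisfy $|i-N'_t|<2\ell/\eta$. They therefore produce at most $C/\eta$ values of $u^*$. There are at most $C\log T$ values of $\ell$. Hence the sets $\mathcal C_r=\{S(u^*):|u|=rn\}$ satisfy
$$\sum_{r<k}|\mathcal C_r|\le M.$$
These sets are independent of $\omega$.

**Step 2: a recursion.** Let $U_r$ be the position of the $\omega$-path at time $rn$, and put $x_r=S(U_r^*)\in\mathcal C_r$. Since $u^*\ge u$ is $\mathcal F_u$-measurable, $U_r^*$ is a stopping point. Thus
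$$E^\omega N_n^{U_r^*}=fn+E^\omega F_n(\tau_{x_r}\omega).$$
Call $x$ *bad* if $F_n(\tau_x\omega)<G-2$. For every $x$,
$$F_n(\tau_x\omega)\ge G-2-2H\mathbf 1_{\{x\text{ bad}\}}-(-H-F_n(\tau_x\omega))_+ .$$
Take expectations in (3.1) and use (2.3). This gives $F_{(r+1)n}\ge(1-\zeta)F_{rn}+G-e_r$, where
$$e_r=4\Lambda+\zeta Z_{rn}+E^\omega\big[2H\mathbf 1_{\{x_r\text{ bad}\}}+(-H-F_n(\tau_{x_r}\omega))_++n\mathbf 1_{\mathcal R^c}\big].$$
As $\zeta k^2\le1$, iteration yields $F_T\ge kG-H-\sum_{r<k}e_r$. Let $B$ be the number of $r<k$ for which $x_r$ is bad. Then
$$\begin{aligned}F_T\ge{}&kG-2H-4\Lambda k-2HE^\omega B-\zeta\sum_{r<k}(Z_{rn}-kH)_+\\&-E^\omega\sum_{r<k}\sum_{x\in\mathcal C_r}(-H-F_n(\tau_x\omega))_+-TP^\omega(\mathcal R^c).\end{aligned}\tag{3.2}$$
By independence and translation invariance, the double sum has mean at most $M E_q(-H-F_n)_+$.

**Step 3: counting bad blocks.** Let $\mathcal L$ be the event that $|Y(w)|\le D$ for all $|w|\le n$. Put $\widetilde F=E^\omega[(N_n-fn)\mathbf 1_{\mathcal L}]$. Then $|\widetilde F-F_n|\le1$, and $\widetilde F$ depends only on the sites with $|\lambda\cdot x|\le D$.

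If $x$ is bad, then $\widetilde F(\tau_x\omega)<G-1$, and this event has probability at most $\pi$. So $m$ given sites whose $\lambda$-coordinates are pairwise more than $2D$ apart are all bad with probability at most $\pi^m$.

Consequently, outside an event of probability $(M\pi)^m$, there are at most $m-1$ real numbers such that every bad site of $\bigcup_r\mathcal C_r$ has $\lambda$-coordinate within $2D$ of one of them. On the event of Lemma 2.1(a), each block with $x_r$ bad stays within $4D$ of one of these numbers. Now (2.2) gives
$$P_q\big(B>16m\Lambda^2\sqrt k\big)\le(M\pi)^m+\text{negligible}.$$
Insert this in (3.2), using $B\le k\le H$. ∎

## 4. A finite-size criterion

**Proposition 4.1.** *Let $q\in[p,1)$ and $0<a\le1$. There are $A,n_*$ with the following property. Suppose that $n\ge n_*$, $0<g\le1$, $(\log n)^A\le z\le gn$, and*
$$P_q(F_n<gn)\le z^{-a}.$$
*Suppose also that one of the following holds:*

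*(i) $g\ge z^{-a/100}$;*

*(ii) $\bar s_t\le gt\,(zt/n)^{-a}$ for all $t\ge n$.*

*Then $P_q(N_t\le(f+g/4)t)$ is negligible as $t\to\infty$.*

*Proof.* Starting from $n_0=n$ and $g_0=g$, define
$$z_j=zn_j/n,\qquad k_j=\lfloor z_j^{a/20}\rfloor,\qquad n_{j+1}=k_jn_j,\qquad g_{j+1}=g_j-gk_j^{-1/8}.$$
We have $z_j\le gn_j$ and $\log n_{j+1}\le z_j^{1/A}+2\log z_j$. If $A$ and $n_*$ are large, then $g_j\ge g/2$ for all $j$, and the horizon $n_{j+1}$ has $\Lambda\le k_j^{1/30}$.

We show by induction that $\pi_j=P_q(F_{n_j}<g_jn_j)\le z_j^{-a/2}$. Apply Lemma 3.1 with blocks of length $n_j$ and
$$k=k_j,\qquad G=g_jn_j,\qquad H=k^{1/4}gn_j,\qquad \zeta=k^{-2},\qquad m=2.$$
Then $M\le k^4\le z_j^{a/5}$. In case (i), $H\ge3n_j$ and the tail terms vanish. In case (ii), they total at most $4gn_jz_j^{-4a/5}$.

Also $m\Lambda^3\sqrt kH\le\frac12k^{7/8}gn_j$, whereas $kG-g_{j+1}n_{j+1}=k^{7/8}gn_j$. Markov's inequality gives
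$$\pi_{j+1}\le4k^{3/8}z_j^{-3am/10}+8z_j^{-4a/5}+2\varepsilon_{n_{j+1}}\le z_j^{-0.55a}\le z_{j+1}^{-a/2}.$$

For all large $j$ we have $H\ge3n_j$ in both cases, so the middle term can be omitted. For any fixed $m$, the first inequality then holds for all large $j$. Hence $\pi_j$ is negligible as a function of $n_j$.

Given $t$, choose $j$ with $n_j^2\le t<n_{j+1}^2$. W.o.p., $F_{n_j}(\tau_x\omega)\ge gn_j/2$ for every $x$ within distance $t$ of the origin. For such $\omega$, apply Azuma's inequality to the increments of $N$ over blocks of length $n_j$. It gives $P^\omega(N_t\le(f+g/4)t)\le e^{-cg^2\sqrt t}$ for large $t$. ∎

## 5. Choosing the scale

### Repeating a rare deviation

For an integer $K\ge2$ put
$$\Psi_n(K)=\sum_yE\min\{1,K\theta_n(y),K(1-\theta_n(y))\}.$$
This counts at full weight the deviations that have conditional probability at least $1/K$. The next lemma gives such a deviation $K$ independent chances to occur.

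**Lemma 5.1.** *For large $n$, $2\le K\le n$ and $T=\lceil K^2n\log^{33}n\rceil$,*
$$\Psi_n(K)\le2\sigma_n+128\sigma_T+n^{-10}.$$

*Proof.* Follow the median path from $u_1=0$. Let $u_{l+1}$ be its first point whose $Y$-value is more than $2D$ from each of $Y(u_1),\dots,Y(u_l)$. Let $t_l=|u_l|$, with $t_l=\infty$ if there is no such point.

We claim that $P(t_K\le T-n)\ge1/2$. By Lemma 2.2, w.o.p. the median path takes at least $T/(2\Lambda)$ steps of each type by time $T-n$. If $t_K>T-n$, its $Y$-values up to that time lie in $4K$ intervals of length $D$. Lemma 2.1(b) then allows, w.o.p., only $4K\Lambda\sqrt{nT}<T/(2\Lambda)$ active steps. This proves the claim.

Below, $l$ ranges over the indices $l\le K$ with $t_l\le T-n$. For $0<\alpha\le1/2$, consider the following strategy. Follow the median path to $u_l$, then the $\alpha$-quantile path from $u_l$ for $n$ steps, then the median path from the point reached. Let $W_l(\alpha)$ be its first coordinate at time $T$. This is nonincreasing and left-continuous in $\alpha$. By freshness,
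$$E[W_l(\alpha)-W_l(1/2);\,t_l\le T-n]=P(t_l\le T-n)\,E[Q_n(\alpha)-Q_n].\tag{5.1}$$

Fix stacks satisfying Lemma 2.1(a), and fix $y$. Let $a_l(y)$ be the length of $\{\alpha\le1/K:W_l(\alpha)\ge y\}$. For those $l$ with $a_l(y)>0$, put
$$A_l=\{N_n^{u_l}\ge Q_n^{u_l}(a_l(y))\}.$$
These events depend on disjoint slabs, so they are $\widehat P$-independent. Moreover $\widehat P(A_l)\ge a_l(y)$.

Consider the first and third parts of the strategy with $\alpha=a_l(y)$. Let $A_l'\subset A_l$ require in addition that the arrow paths from the starting points of these two parts do at least as well as their medians. Harris's inequality gives $\widehat P(A_l')\ge\widehat P(A_l)/4$. By order, $N_T\ge y$ on $A'_l$.

With $\Sigma=\sum_l\widehat P(A_l)$, the second moment method gives
$$\theta_T(y)\ge\frac{(\Sigma/4)^2}{\Sigma+\Sigma^2}\ge\frac{\min\{1,\Sigma\}}{32}\ge\frac1{32}\sum_la_l(y).$$
Summing over $y>Q_T$,
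$$\sum_l\int_0^{1/K}(W_l(\alpha)-Q_T)_+\,d\alpha\le32\,\widehat E(N_T-Q_T)_+ .$$

Harris's inequality for decreasing events gives $\widehat P(N_T\le W_l(1/2))\ge1/8$. Hence $(Q_T-W_l(1/2))_+\le8\widehat E(Q_T-N_T)_+$. Together these yield
$$\sum_l\int_0^{1/K}\big(W_l(\alpha)-W_l(1/2)\big)\,d\alpha\le32\,\widehat E|N_T-Q_T|.$$

For the exceptional stacks, the left side is at most $T$. Take expectations and use (5.1), noting that $Q_n(\alpha)-Q_n=\#\{y:\alpha\le\theta_n(y)<1/2\}$. We obtain
$$\sum_yE[\min\{1,K\theta_n(y)\};\,\theta_n(y)<1/2]\le64\sigma_T+\text{negligible}.$$
Mirror symmetry treats the terms with $\theta_n(y)>1/2$. Those with $\theta_n(y)=1/2$ contribute at most $2\sigma_n$. ∎

Let $Q_n^-(\alpha)=\min\{y:\widehat P(N_n\le y)\ge\alpha\}$ be the mirror image of $Q_n(\alpha)$. Put
$$w_n(K)=E[Q_n(1/K)-Q_n^-(1/K)]=E\,\#\{y:1/K\le\theta_n(y)\le1-1/K\}.$$

**Lemma 5.2.** $\limsup_n\log\sigma_n/\log\log n=\infty$.

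*Proof.* Concatenate $K$ quantile paths of length $n$ and level $1/K$. Harris's inequality and freshness give $EQ_{Kn}(K^{-K})\ge K\,EQ_n(1/K)$. With the mirror inequality, this gives
$$Kw_n(K)\le w_{Kn}(K^K)\le\Psi_{Kn}(K^K).$$
Also $\sigma_n\le w_n(K)+\Psi_n(K)/K$. Take $K=600$. For large $n$, Lemma 5.1 gives
$$600\,\sigma_n\le260\max_{n\le t\le n\log^{34}n}\sigma_t+2n^{-10}.$$
So if $n$ is large and $\sigma_n\ge n^{-2}$, then $\sigma_t\ge2\sigma_n$ for some $t\in[n,n\log^{34}n]$. Iteration produces $n_j$ with $\sigma_{n_j}\ge c2^j$ and $\log n_j\le Cj^2$, as required.

It remains to start the iteration. We have
$$|N_t-Q_t|+|N_{t+1}-Q_{t+1}|\ge|\omega(X_t)-(Q_{t+1}-Q_t)|.$$
Given the stacks and that $X_t$ is a new site, $\omega(X_t)$ is Bernoulli$(p)$. Hence $\sigma_t+\sigma_{t+1}\ge\min\{p,1-p\}P_p(X_t\text{ is new})$. The expected range is infinite, by (2.2) with $n=1$. So $\sum_t\sigma_t=\infty$, and $\sigma_n\ge n^{-2}$ infinitely often. ∎

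### Tails above the diffusive scale

Put $\gamma=\limsup_n\log\bar s_n/\log n\in[0,1]$.

**Lemma 5.3.** *If $\beta>\max\{\gamma,1/2\}$, then $|N_t-ft|\le t^\beta$ w.o.p. under $P_p$.*

*Proof.* Let $\chi\le1$ be the infimum of the $\beta\ge0$ for which the conclusion holds. Suppose that $\Delta=\chi-\max\{\gamma,1/2\}>0$.

Given a large $t$, put $k=\lfloor t^{\Delta/20}\rfloor$ and $n=\lfloor t/k\rfloor$. For small $\delta>0$ let $\beta=\min\{1,\chi+\delta\}$. Apply Lemma 3.1 with
$$q=p,\qquad H=5n^\beta,\qquad G=-H/k,\qquad\zeta=k^{-2}.$$
By (2.3), $\pi\le2ks_n/H$, so $M\pi\le n^{-\Delta/2}$.

The tail terms are negligible. For the first this follows from the definition of $\chi$. For the second, w.o.p. $|N_r-fr|$ and $|N'_r-fr|$ are at most $T^\beta$ for all $r\le T$. So $Z_r$ exceeds $5T^\beta\le kH$ only by a variable of negligible mean.

Since $m$ is arbitrary, $F_{kn}\ge-\sqrt k\,n^{\chi+2\delta}$ w.o.p. Mirror symmetry gives the matching upper bound. As $\chi>1/2$ and $|t-kn|<k$, a small choice of $\delta$ gives some $\chi'\in(1/2,\chi)$ such that
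$$|F_t|\le t^{\chi'}\quad\text{w.o.p.}$$

Now split $t$ again, with $k=\lfloor t^\kappa\rfloor$ and $n=\lfloor t/k\rfloor$, where $\kappa>0$ and $\kappa+(1-\kappa)\chi'<\chi$. W.o.p. the environment has two properties at all sites $x$ within distance $t$ of the origin. First, $|F_n(\tau_x\omega)|\le n^{\chi'}$. Second, $P^{\tau_x\omega}(|N_n-fn|>n^{\chi+\delta})$ is bounded by a negligible sequence.

For such an environment, truncate the block increments of $N_r-fr$ at $\pm n^{\chi+\delta}$. Their conditional means are at most $n^{\chi'}+1$ in absolute value. Azuma's inequality gives, w.o.p.,
$$|N_t-ft|\le3kn^{\chi'}+\sqrt k\,n^{\chi+\delta}\log t .$$
For small $\delta$, the right side is bounded by a power of $t$ with exponent less than $\chi$. This is a contradiction. ∎

### Good scales

**Proposition 5.4.** *There is an infinite set $\mathcal N\subset\mathbb N$ along which $\log s_n/\log\log n\to\infty$ and the following hold.*

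*(a) Either $\log s_n/\log n\to1$ along $\mathcal N$, or there is $\vartheta\in(0,1)$ such that $\bar s_t\le s_n(t/n)^\vartheta$ whenever $t\ge n\in\mathcal N$.*

*(b) For every $\delta\in(0,1/2)$ there is $\delta'>0$ such that, for all large $n\in\mathcal N$, there are integers $y_-\le y_+$ depending only on the stacks with*
$$E(y_+-y_-)\le s_n^{1+\delta},\qquad E_p\big[(N_n-y_+)_++(y_--N_n)_+\big]\le s_n^{1-\delta'}.$$

*Proof.* By Lemma 5.2, we can choose $n'\to\infty$ with $s_{n'}=\bar s_{n'}$ and $\log s_{n'}/\log\log n'\to\infty$. If $\gamma>0$, we also require $\log s_{n'}/\log n'\to\gamma$.

If $\gamma=1$, take $n=n'$. Otherwise fix $\vartheta\in(\gamma,1)$, with $\vartheta<1/2$ if $\gamma<1/2$. Let $n$ maximize $s_n/n^\vartheta$ over $n\ge n'$. Then (a) holds. Since $s_n\ge s_{n'}(n/n')^\vartheta$, the limits required of $n'$ also hold for $n$.

We turn to (b). If $\gamma\ge1/2$, then $s_n=n^{\gamma+o(1)}$. Take $y_\pm$ to be the integers nearest to $fn\pm s_n^{1+\delta}/3$, and apply Lemma 5.3.

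If $\gamma<1/2$, take $K=\lfloor s_n^\delta\rfloor$, $y_+=Q_n(1/K)$ and $y_-=Q_n^-(1/K)$. Then $E(y_+-y_-)=w_n(K)\le K\sigma_n$. By Lemma 5.1 and (a), the expected overshoot is at most
$$\Psi_n(K)/K\le Cs_nK^{2\vartheta-1}\log^{17}n.$$
This suffices, because $2\vartheta<1$ and $\log n=s_n^{o(1)}$. ∎

## 6. Raising the density

**Lemma 6.1.** *Given $0<p'<q<1$, there are $\kappa\in(0,1)$ and $C$ with the following property. Let $V$ be an increasing function of finitely many coordinates of $\omega$, with $\max V-\min V\le W$. Let $\nu$ be a finitely supported probability measure on $\mathbb Z^d$, and put $\overline V=\sum_x\nu(x)\,V\circ\tau_x$. Then*
$$E_q(E_{p'}V-\overline V)_+\le CW\|\nu\|_\infty^\kappa .$$

*Proof.* We may assume $0\le V\le1$. Let $\partial_yV\ge0$ be the change in $V$ when $\omega(y)$ is switched from $0$ to $1$. Russo's formula states that $\frac d{dr}E_rV=\sum_yE_r\partial_yV$. So for some $r\in[p',(p'+q)/2]$, this sum is at most $I=2/(q-p')$. Therefore
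$$\sum_yE_r\partial_y\overline V\le I,\qquad \max_yE_r\partial_y\overline V\le I\|\nu\|_\infty .$$

Let $\omega$ have density $q$. Thin its ones independently to obtain $\omega^-$ of density $r$, and put $V^-=E[\overline V(\omega^-)\mid\omega]$. Then $V^-\le\overline V$ and $E_qV^-=E_rV\ge E_{p'}V$. It therefore suffices to bound $\operatorname{Var}_q(V^-)$.

Let $c_J$, for finite $J\subset\mathbb Z^d$, be the coefficients of $\overline V$ in the orthonormal product basis at density $r$. Conditioning on $\omega$ maps the basis function indexed by $J$ to $\varrho^{|J|}$ times the corresponding basis function at density $q$, where
$$\varrho^2=\frac{r(1-q)}{q(1-r)}.$$
This is bounded away from $1$, uniformly over the possible $r$.

We use hypercontractivity for biased product measures [12, Chapter 10]. It provides $w\in(1,2)$, depending only on $p',q$, such that $\sum_J\varrho^{2|J|}\hat h(J)^2\le(E_r|h|^w)^{2/w}$ for every function $h$ of finitely many coordinates. Apply this to $h=\partial_y\overline V\in[0,1]$ to get
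$$\operatorname{Var}_q(V^-)=\sum_{J\ne\emptyset}\varrho^{2|J|}c_J^2\le\sum_y\sum_{J\ni y}\varrho^{2(|J|-1)}c_J^2\le\sum_y(E_r\partial_y\overline V)^{2/w}\le I^{2/w}\|\nu\|_\infty^{2/w-1}.$$
Take $\kappa=1/w-1/2$. ∎

### Proof of Theorem 1.3

Take $p=(p_-+p_+)/2$ and the set $\mathcal N$ of Proposition 5.4. By mirror symmetry and passage to a subset, we may assume $E_pN_n\ge fn$ on $\mathcal N$. We prove the first alternative of the theorem.

Put $q=p_+$ and $p'=(p+q)/2$. Take $\kappa$ from Lemma 6.1, and apply Proposition 5.4(b) with $\delta=\kappa/8$. Let $n\in\mathcal N$ be large, and write $s=s_n$. Define
$$\widetilde N=y_-+\sum_{y_-<y\le y_+}\mathbf 1_{\{N_n\ge y\}},\qquad V(\omega)=E^\omega\widetilde N-fn.$$
Thus $\widetilde N$ is $N_n$ truncated to $[y_-,y_+]$. The function $V$ is increasing, and its oscillation is at most $s^{1+\delta}$.

**A gain in mean.** We have $E_pV\ge|E_pN_n-fn|-s^{1-\delta'}$.

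For an increasing event $A$ depending on finitely many sites, Russo's formula and the Poincaré inequality give $\frac d{dr}P_r(A)\ge P_r(A)(1-P_r(A))$. Hence $P_{p'}(A)-P_p(A)\ge c\min\{P_p(A),1-P_p(A)\}$. Applying this given the stacks,
$$E_{p'}V-E_pV\ge c\,E\sum_{y_-<y\le y_+}\min\{\theta_n(y),1-\theta_n(y)\}\ge c(\sigma_n-s^{1-\delta'}).$$
So $E_{p'}V\ge3G$, where $G=c_1s$ and $c_1\in(0,1/2)$ is a constant.

**A gain with high probability.** By (2.1), $N_n\ge N_n^{(0,j)}-j$. Average this over $0\le j<\ell=\lceil\sqrt s\rceil$ to get
$$F_n\ge\sum_x\nu(x)\,F_n\circ\tau_x-\ell,\qquad \nu(x)=\frac1\ell\sum_{j<\ell}P(S(0,j)=x).$$
Here $\|\nu\|_\infty\le C\ell^{-1/2}$. This is clear if $\mu_0$ is a point mass, and otherwise follows from $P(S(0,j)=x)\le C(j+1)^{-1/2}$.

Moreover $F_n\ge V-E^\omega(y_--N_n)_+$. By monotonicity, the last term has $P_q$-mean at most $s^{1-\delta'}$. Since $\ell\le G$, Lemma 6.1 gives a constant $b\in(0,1)$ such that
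$$E_q(2G-F_n)_+\le Cs^{1+\delta-\kappa/4}+s^{1-\delta'}\le Gs^{-b}.\tag{6.1}$$
In particular, $P_q(F_n<G)\le s^{-b}$.

**Conclusion.** If $\log s_n/\log n\to1$, apply Proposition 4.1(i) with $g=G/n$, $z=G$ and $a=b$.

Otherwise $\bar s_t\le s(t/n)^\vartheta$ for all $t\ge n$. Apply Lemma 3.1 with
$$k=\lfloor s^{b/10}\rfloor,\qquad H=G,\qquad \zeta=s^{-b/2},\qquad m=1.$$
By (6.1) and (2.3), its right side is at most $Ck^2\Lambda^3s^{-b/2}G$. Since $\Lambda=s^{o(1)}$,
$$P_q(F_{kn}<kG/2)\le Ck\Lambda^3s^{-b/2}\le1/k.$$
Put $g=G/(2n)$, $z=k$ and $a=(1-\vartheta)/2$. For $t\ge kn$,
$$\bar s_t\le(2/c_1)\,gt\,(t/n)^{-2a}\le gt\,\big(zt/(kn)\big)^{-a}.$$
Also $z\le gkn$, and $z$ exceeds any fixed power of $\log(kn)$ when $n\in\mathcal N$ is large. So Proposition 4.1(ii) applies at scale $kn$. ∎

## 7. Proof of Theorem 1.1

### Strict monotonicity

The function $\phi$ is nondecreasing, because $N_n$ is increasing in $\omega$. If it were not strictly increasing, we would have $\phi(p_-)=\phi(p_+)=f$ for some $0<p_-<p_+<1$. By (1.1), both probabilities in Theorem 1.3 would then tend to $1$, a contradiction. This also proves Corollary 1.2.

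### Continuity and concentration

**Lemma 7.1.** *Fix $[p_0,p_1]\subset(0,1)$ and $\epsilon\in(0,1)$. There is $k_0$ with the following property. If $q\in[p_0,p_1]$, $\alpha\le1$, and $P_q(N_n<\alpha n)\le k_0^{-16}$ for some $n\ge k_0^2$, then $P_q(N_t\le(\alpha-3\epsilon)t)$ is negligible.*

*Proof.* We may assume $\alpha\ge3\epsilon$. Theorem 1.3 with $f=0$ and with $f=1$ gives $c_0>0$ such that $c_0n\le N_n\le(1-c_0)n$ w.o.p. By monotonicity, this holds uniformly in $q\in[p_0,p_1]$.

Write $\pi(n,\alpha)=P_q(N_n<\alpha n)$. We claim that for large $k$, $n\ge k^2$ and $\alpha\in[0,1]$,
$$\pi(kn,\alpha-k^{-1/4})\le k^7\pi(n,\alpha)^2+k^{-30}.\tag{7.1}$$

Use Lemma 2.1 with $T=kn$ and $L=\log k$. Outside an event of probability $k^{-30}$, its conclusions hold, and each of the $k$ blocks of the arrow path contains at least $c_0n$ steps of each type. The last assertion follows by a union bound over starting points.

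A *grid point* is a point $w$ with $|w|\in\{0,n,\dots,(k-1)n\}$ whose first coordinate is a multiple of $\lceil n/k\rceil$. There are at most $2k^3$ grid points. Call $w$ *slow* if $N_n^w<\alpha n$. Let $w_r$ be the nearest grid point weakly west of the path on the antidiagonal $|w|=rn$. By order,
$$N_{(r+1)n}-N_{rn}\ge N_n^{w_r}-n/k.$$

Call a pair $w,w'$ *distant* if $w'\ge w+(n,n)$ and $|Y(w)-Y(w')|>2D$. Given stacks satisfying Lemma 2.1(a), the members of a distant pair are slow independently. Their conditional probabilities of being slow depend on disjoint parts of the stacks. So the probability that Lemma 2.1(a) holds and some distant pair is slow is at most $4k^6\pi(n,\alpha)^2$.

Suppose there is no such pair, and let $r_0$ be the first index, if any, with $w_{r_0}$ slow. For $r\ge r_0+2/c_0$ we have $w_r\ge w_{r_0}+(n,n)$. If such a $w_r$ is slow, block $r$ must therefore stay within $5D$ of $Y(w_{r_0})$. By Lemma 2.1(b), at most $CL^2\sqrt k$ of the $w_r$ are slow. This proves (7.1).

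Iterate with $n_0=n$, $n_{j+1}=k_jn_j$ and $k_{j+1}=\lfloor k_j^{3/2}\rfloor$. The condition $n_j\ge k_j^2$ is preserved, and $n_j\le nk_j^3$. If $k_0$ is large, then $\sum_jk_j^{-1/4}\le\epsilon$, and induction on (7.1) gives
$$\pi(n_j,\alpha-\epsilon)\le k_j^{-16}.$$
This is at most $n_j^{-5}$ for large $j$. With $f=\alpha-3\epsilon$, Markov's inequality gives $P_q(F_{n_j}<\epsilon n_j)\le n_j^{-5}/\epsilon$. Apply Proposition 4.1(i) at a large scale $n_j$, with $p=q$, $a=1$, $g=\epsilon$ and $z=\epsilon n_j$. ∎

Fix $p\in(0,1)$ and take $\alpha=\phi(p)-\epsilon$. By (1.1), $P_p(N_n<\alpha n)\to0$. For fixed $n$, this probability is a polynomial in the density. So Lemma 7.1 applies to every $q$ in a neighbourhood of $p$.

Together with mirror symmetry, this shows that $|N_t/t-\phi(p)|\le4\epsilon$ w.o.p. under $P_q$, for all $q$ near $p$. Hence $\phi$ is continuous at $p$. Part (b) follows on taking $q=p$, because $X_n-nv_0-N_n(v_1-v_0)$ is a martingale with bounded increments.

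### Invariance principles

Suppose $v(p)\ne0$, and choose $e\in\{\pm e_i\}$ with $v(p)\cdot e=2c>0$. We use the regeneration structure of Sznitman and Zerner [17], which does not require ellipticity (see [3, Section 2]). Let $R$ be the first positive time at which $X\cdot e$ reaches a new maximum and never afterwards falls below it.

The level $X_R\cdot e$ is stochastically bounded by $1+\sum_{i\le J}(1+M_i)$. Here $J$ is geometric. The $M_i$ are independent copies of the maximum of $X\cdot e$ before it first becomes negative, conditioned on its becoming negative. By (b),
$$P(M_1\ge r)\le C\sum_{n\ge r}P_p(X_n\cdot e<0)$$
is negligible. Thus $X_R\cdot e$ has all moments. So does $R$, since
$$P_p(R>n)\le P_p(X_R\cdot e>cn)+P_p(X_n\cdot e\le cn).$$

The pieces of path between regeneration times are i.i.d., so Donsker's theorem gives the annealed invariance principle, as in [15].

For the quenched statement we use [13, Theorem 1.1]. It gives the quenched invariance principle for a directionally transient walk with bounded steps in an i.i.d. environment, under three conditions. The regeneration time must have a finite moment of some order greater than $176d$, the walk must not be confined to a line, and it must not be almost surely deterministic given the environment. All three hold here unless both $\mu_i$ are point masses. This proves (c). ∎
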